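\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\TT}{\mathbb T}
\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cB}{\mathcal B}
\newcommand{\sL}{\mathscr L}\newcommand{\sX}{\mathscr X}
\newcommand{\sD}{\mathscr D}\newcommand{\sV}{\mathscr V}
\newcommand{\sN}{\mathsf N}\newcommand{\sT}{\mathsf T}\newcommand{\sK}{\mathsf K}
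\newcommand{\be}{\boldsymbol\eta}\newcommand{\bV}{\bar V}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[The definite anticyclotomic main conjecture]{The definite anticyclotomic main conjecture for unramified Rankin--Selberg motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu, Tian and Xiao proved that the anticyclotomic $p$-adic $L$-function of a Rankin--Selberg motive for $\GL(n)\times\GL(n+1)$, of minimal weight and root number $1$, is divisible by the characteristic ideal of its Selmer group. We prove the opposite divisibility for every $n\geq2$, for everywhere unramified representations at non-anomalous ordinary primes with large Galois image, provided that the $p$-adic $L$-function is nonzero and that one quadratic twist has even Selmer rank. This gives the main conjecture, with $p$ inverted, in these cases, which include products of symmetric powers of elliptic curves. The proof rests on Smith theory over the field obtained by adjoining the $p$-th roots of unity, where a theta function on a definite unitary group becomes constant modulo $p$.
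\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an elliptic curve, the two halves of the anticyclotomic main conjecture have different origins. The upper bound for the Selmer group comes from the Euler system of Bertolini and Darmon \cite{BD05}, axiomatized by Howard \cite{How06}. The lower bound comes from the Eisenstein congruences of Skinner and Urban \cite{SU14}. Liu \cite{Liu23} formulated the conjecture for the central values of Rankin--Selberg motives of $\GL(n)\times\GL(n+1)$ over CM fields. Building on \cite{LTXZZ}, Liu, Tian and Xiao \cite{LTX} proved the upper bound for every $n$, and further upper bounds appear in \cite{LS,Liu24}.

We know of no lower bound for these motives in the literature when $n\geq2$. The Eisenstein series whose constant terms contain the Rankin--Selberg $L$-function are not holomorphic, and in minimal weight they are not cohomological either. Here we obtain the lower bound by a method that needs no Eisenstein congruence.

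Let $F/F^+$ be a CM extension with $d=[F^+:\Q]\geq2$, in which the places above $2$ split. Let $p$ be a prime and $\omega$ the Teichm\"uller lift of the mod $p$ cyclotomic character. Throughout, $\cF/F$ is an anticyclotomic extension with Galois group a power of $\Z_p$, ramified at every $p$-adic place. The maximal one has group $\Z_p^d$.

\subsection{Main results: the symmetric power setting}

Let $A,A'$ be modular elliptic curves over $F^+$, without complex multiplication and not geometrically isogenous. Put $V=\Sym^{n-1}V_p(A)\otimes\Sym^nV_p(A')(1-n)$. Let $\sL_\cF$ be the $p$-adic $L$-function and $\sX_\cF$ the dual Bloch--Kato Selmer group over $\cF$, both with $p$ inverted, as in \cite[\S1.1]{LTX}.

\begin{theorem}\label{th:elliptic}
Suppose that $A$ and $A'$ have good reduction everywhere, that $n\geq2$, and that $dn(n+1)/2$ is even, so that the root number is $1$. Let $p$ be sufficiently large. Assume that every $p$-adic place of $F^+$ splits in $F$ and is ordinary for both curves, with unit roots $\alpha,\alpha'$ for which the $2n+1$ numbers
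\[
\alpha^{n-1},\alpha^{n-3},\ldots,\alpha^{1-n},\qquad \alpha'^{\,n},\alpha'^{\,n-2},\ldots,\alpha'^{\,-n}
\]
are distinct modulo $p$. If $\sL_\cF\neq0$ and $\dim H^1_f(F,V\otimes\omega^{(p-1)/2})$ is even, then $\sL_\cF$ generates the characteristic ideal of $\sX_\cF$.
\end{theorem}

\subsection{Main results: the automorphic setting}

Let $n\geq2$. For $k=n,n+1$, let $\Pi_k$ be a conjugate self-dual cuspidal representation of $\GL_k(\A_F)$ that is cohomological for trivial coefficients. Let $\wp\mid p$ be a prime of a strong coefficient field, and $r_k$ the $\wp$-adic Galois representation of $\Pi_k$, with $r_k^c\simeq r_k^\vee(1-k)$. Put
\[
\Pi=\Pi_n\times\Pi_{n+1},\qquad V=r_n\otimes r_{n+1}(n),\qquad K=F(\mu_p).
\]
A bar denotes the residual representation. The objects $\sL_\cF$ and $\sX_\cF$ are those of \cite[\S1.2]{LTX}. We impose the following conditions.
\begin{enumerate}[label=(H\arabic*)]
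\item Both $\Pi_k$ are unramified at all finite places, and $\Pi$ has root number $1$.
\item The prime $\wp$ is admissible \cite[Definition~5.1.2]{LTX}; in particular $p>2n+2$ and $p$ is unramified in $F$. The class number of $F$ is prime to $p$. The $p$-adic places of $F^+$ split in $F$, and both $\Pi_k$ are ordinary there.
\item At every $p$-adic place of $K$, the $2n+1$ characters occurring in $\bar r_n\oplus\bar r_{n+1}^\vee$ are distinct.
\item Both groups $\bar r_k(G_K)$ are enormous in the sense of \cite{ACC}. The group $(\bar r_n\oplus\bar r_{n+1})(G_K)$ has no quotient of order $p$ and acts absolutely irreducibly on $\bV$. It contains elements $\tau_0,\tau_1$, regular semisimple in both factors, with $\bV^{\tau_0}=0$ and $\bV^{\tau_1}\neq0$.
\item The dimension of $H^1_f(F,V\otimes\omega^{(p-1)/2})$ is even.
\end{enumerate}

\begin{theorem}\label{th:main}
Assume \textup{(H1)--(H5)}. If $\sL_\cF\neq0$, then $\sL_\cF$ generates the characteristic ideal of $\sX_\cF$.
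\end{theorem}

This is the equality predicted by \cite[Conjecture~6.4]{Liu23}, of which \cite[Theorem~1.2.3(1)]{LTX} proves one divisibility.

\begin{corollary}\label{co:main}
Under the hypotheses of Theorem \ref{th:main}, for every character $\chi$ of finite order of $\Gal(\cF/F)$, including the trivial one,
\[
L(\tfrac12,\Pi\otimes\chi)=0\iff H^1_f(F,V\otimes\chi)\neq0.
\]
\end{corollary}

\begin{remark}
These results fall short of the full conjecture. We treat neither root number $-1$ nor ramified representations. As in \cite{LTX}, the nonvanishing of $\sL_\cF$ is assumed. The twist in (H5) has root number $1$, so (H5) is predicted by the parity conjecture, but we do not prove it. On the other hand, we assume nothing about $\mu$-invariants, the size of residual Selmer groups, or congruence numbers.
\end{remark}

\subsection{Structure and strategy}

Over $K$ the cyclotomic character is trivial modulo $p$. Hence the residual Selmer group at the centre also governs congruences between stable forms on a definite $\mathrm U(2n+1)$ and endoscopic forms of type $\Pi_n\boxplus\Pi_{n+1}^\vee$. When it vanishes, we construct two forms whose Petersson product is a unit. The first is a sum of eigenforms whose parameters contain $\Pi_n$, and the second a sum of eigenforms whose parameters contain $\Pi_{n+1}^\vee$. The action of $\mu_p$ shows that the unramified theta function is congruent to $1$, so the Fourier--Jacobi period of the two forms is also a unit. By the Ichino--Ikeda formula, every term of this period contains a square root of the central value as a factor. So that value is nonzero.

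Two reductions turn this into the main conjecture. First, we add variables by twisting at auxiliary primes. A zero of the quotient of the analytic by the algebraic $p$-adic $L$-function persists in the new variables, while the Selmer group can be made to vanish along it. Second, we move to a nearby weight in the Hida family, where the endoscopic forms are cohomological.

We treat the auxiliary variables on the algebraic side in \S\ref{s:selmer} and on the analytic side in \S\ref{s:L}. Smith theory occupies \S\ref{s:smith}, and the theorems are proved in \S\ref{s:main}.

We use Smith theory in the manner of Treumann and Venkatesh \cite{TV16}. Lattices with an automorphism of order $p$ are a known source of theta series congruent to $1$; see \cite{BN07}. Comparing congruence modules with $L$-functions by separating variables goes back to Hida and Tilouine \cite{HT93}. Our auxiliary variables combine the horizontal $p$-adic $L$-functions of \cite{KN} with the ultraprimes of \cite{Swe}, and the reduction of Selmer ranks is modelled on \cite{MR04}.

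\subsection{Notations and conventions}

\begin{itemize}
\item We fix an isomorphism $\mathbb C\simeq\mathbb C_p$ inducing $\wp$. The words \emph{unit} and \emph{bounded} refer to the $p$-adic absolute value.
\item $O$ is the ring of integers of a sufficiently large $p$-adic coefficient field, with uniformizer $\varpi$ and residue field $\F$. Its completed maximal unramified extension is $W$. We fix a stable lattice $T\subset V$.
\item $\epsilon$ is the cyclotomic character. Class field theory is normalized by geometric Frobenius elements. Anticyclotomic characters are viewed as characters of $\mathrm U(1)$ through $x\mapsto x/x^c$.
\item For a nonzero element $a$ of a power series ring over $O$ with $p$ inverted, $\bar a$ is the reduction of $\varpi^{-\ord_\varpi(a)}a$ modulo $\varpi$.
\item We fix a non-principal ultrafilter on the positive integers. Limits in $j$ and the phrase \emph{almost all $j$} refer to it.
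\item For a definite unitary group $G$ over a totally real field $L^+$, we put $[G]=G(L^+)\backslash G(\A_{L^+}^\infty)$.
\end{itemize}
Conditions (H1)--(H5) are in force until the proof of Theorem \ref{th:elliptic}.

\section{Selmer groups in auxiliary families}\label{s:selmer}

This section enlarges the Iwasawa algebra by tame variables and shows that doing so lowers Selmer ranks along divisors.

\subsection{Auxiliary data}

A prime $q$ of $F$ is \emph{regular} if it has degree one, its residue characteristic is unramified in $F$, $\|q\|\equiv1\bmod p$, and both $\bar r_k(\Fr_q)$ are regular semisimple. Let $\Delta_q$ be the $p$-part of $(O_F/q)^\times$. For a set $Q$ of regular primes with distinct residue characteristics, let $\Upsilon_Q$ be the Galois group of the maximal pro-$p$ anticyclotomic extension unramified outside $p$, $Q$ and $Q^c$. By (H2) it is the product of its inertia subgroups:
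\[
\Upsilon_Q=\Upsilon\times\prod_{q\in Q}\Delta_q,\qquad\Upsilon\simeq\Z_p^d.
\]

\begin{definition}
An \emph{auxiliary datum} $Q$ is a sequence of such sets $Q_j=(q_{1,j},\ldots,q_{r,j})$ with the following two properties for every $i$. We have $\lim\|q_{i,j}\|=1$ in $\Z_p$, and the Frobenius of $q_{i,j}$ is not a $p$-th power in $\Upsilon\times\prod_{i'<i}\Delta_{q_{i',j}}$. We write $Q^-$ for the datum obtained by deleting the last prime.
\end{definition}

Put $R_j=O[[\Upsilon_{Q_j}]]$, with tautological character $\be$, and $R=O[[\Upsilon]][[X_1,\ldots,X_r]]$. Sending $1+X_i$ to a generator of $\Delta_{q_{i,j}}$ gives surjections $R\to R_j$ whose kernels tend to zero. Thus every sequence $a_j\in R_j$ has a limit in $R$. A sequence in $R_j\hat\otimes W$ has a limit in the analogous power series ring $\widetilde R$ over the complete discrete valuation ring $\varprojlim_k(W/\varpi^k)^{\rm ultrapower}$.

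A \emph{finite point} $\eta$ of $R$ is a character of finite order of $\Upsilon\times\Z_p^r$. It defines a character $\eta_j$ of $\Upsilon_{Q_j}$ for almost all $j$. We call such a character \emph{fully ramified} if it ramifies at all places above $p$ and in $Q_j$.

\begin{lemma}\label{le:dense}
A power series with integral coefficients is zero if, for every $c$, it vanishes on a coset of the group of characters of order dividing $p^c$ inside the group of finite points.
\end{lemma}

\begin{proof}
Otherwise we may assume that its reduction is nonzero. Translation by a finite point does not change the reduction. After a translation, the series lies in the ideal generated by the $(1+X)^{p^c}-1$, with $X$ running over the variables. So its reduction has order at least $p^c$ for every $c$, which is absurd.
\end{proof}

\subsection{Selmer matrices}

At $w\mid p$, let $T^+\subset T$ be the step of the ordinary filtration of half the rank. For $i\in\Z/(p-1)$ and an $R_j$-module $M$, let $\Sel_j^{(i)}(M)$ be the group of classes in $H^1(F,T\otimes\omega^i\be\otimes M)$ that are unramified outside $p,Q_j,Q_j^c$ and come from $T^+$ at $p$.

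The corresponding Selmer complex \cite{Nek06} is perfect of Euler characteristic zero. It lies in degrees $1$ and $2$, because $\bV$ is irreducible. By (H3), no subquotient of $\bV\otimes\omega^i$ has invariants at $w\mid p$, so its first cohomology is the group just defined. Hence $\Sel_j^{(i)}(M)=\ker(u_j^{(i)}\otimes M)$ for a square matrix $u_j^{(i)}$ of size $\dim\Sel_j^{(i)}(\F)$, which is bounded in $j$. Put
\[
u^{(i)}=\lim u_j^{(i)},\qquad\Sel_Q^{(i)}(M)=\ker(u^{(i)}\otimes M),\qquad\sD_Q=\det u^{(0)},
\]
where now $M$ is any $R$-module.

Let $P_i=\lim\det(1-\Fr_{q_{i,j}}\mid T\otimes\be)$, for a Frobenius lift with trivial component in $\Delta_{q_{i,j}}$. By the definition of an auxiliary datum, $P_i$ is nonzero modulo $(\varpi,X_i,\ldots,X_r)$. Let $\sV\subset\operatorname{Spec}R$ be the complement of the loci $X_i=P_i=0$. It contains all points of codimension one of $\operatorname{Spec}R$ and of $\operatorname{Spec}R/\varpi$. In the limit, local cohomology at $q_i$ is the Koszul complex of $X_i$ and $\Fr_{q_i}-1$, and local cohomology at $q_i^c$ is its dual. Both are acyclic on $\sV$.

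\begin{lemma}\label{le:selmer}
\begin{enumerate}
\item Up to a unit, $\sD_Q\equiv P_r^2\sD_{Q^-}\bmod X_r$.
\item The image of $\sD_\emptyset$ generates the characteristic ideal of $\sX_\cF$.
\item At every point of $\sV$, the matrices $u^{(i)}$ and $u^{(-i)}$ have the same corank. If $\sD_\emptyset\neq0$ and $\omega^{2i}=1$, this corank is even.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the complexes for $Q$ and $Q^-$ differ by the singular local complexes at $q_r$ and $q_r^c$. Each has determinant $P_r$ up to a unit. Part (2) follows from \cite[Lemma~5.2.6]{LTX}, whose local conditions agree with ours by purity and (H3), since Selmer complexes commute with base change.

For (3), the polarization gives a duality map between the complexes for $i$ and $-i$, whose cone is the sum of the local complexes at $Q_j\cup Q_j^c$ \cite[Chapter~6]{Nek06}. For $\omega^{2i}=1$ it has the symmetry of the Cassels--Tate pairing, since the representation induced to $F^+$ is symplectic. The map and the homotopy expressing the symmetry are matrices of bounded size, so they pass to the limit. Over a local ring of $\sV$ the map is a quasi-isomorphism. This proves the first assertion. It also shows that a self-dual complex is locally represented by an alternating matrix, so the parity of the corank is constant on the irreducible scheme $\sV$.

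At the generic point of $X_r=0$ the complex is that of $Q^-$. So we may assume $Q=\emptyset$. The parity is then even for $i=0$ because $\sD_\emptyset\neq0$, and for $i=(p-1)/2$ by (H5) and specialization at the trivial character.
\end{proof}

\subsection{Lowering the Selmer rank along a divisor}

For a prime element $f$ of $R/\varpi$, with residue field $k(f)$, put $s(f)=\sum_i\dim\Sel_Q^{(i)}(k(f))$.

\begin{proposition}\label{pr:lower}
Assume $\sD_\emptyset\neq0$ and $s(f)>0$. Then $Q$ extends to a datum $Q'$, with ring $R'=R[[Y,X]]$, such that $s(f')<s(f)$ for every prime element $f'$ of $R'/\varpi$ that lies in $(f,X,Y)$ but not in $(X,Y)$.
\end{proposition}

\begin{proof}
Write $k=k(f)$, and let $\mathbf G$ be the ultrapower of $G_F$. Taking limits of cocycles embeds $\Sel_Q^{(i)}(M)$ functorially in $H^1(\mathbf G,T\otimes\omega^i\be\otimes M)$. This is clear for finite $M$, and follows in general by inverse and direct limits.

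Choose $i$ with $\Sel_Q^{(i)}(k)\neq0$. By Lemma \ref{le:selmer}(3) there are nonzero classes $x\in\Sel_Q^{(i)}(k)$ and $y\in\Sel_Q^{(-i)}(k)$, which are independent if $\omega^{2i}=1$. Let $\pi$ denote the projector onto the invariants of $\tau_1$. With the sign that appears in \eqref{eq:reciprocity} below, put
\[
B(g)=\langle\pi x(g),y^c(g)\rangle\pm\langle y(g),\pi x^c(g)\rangle .
\]

\emph{Step 1. There is $g\in\mathbf G$ above $\tau_1$ with $\epsilon(g)=\be(g)=1$ and $B(g)\neq0$.}
By (H4), the elements satisfying the first three conditions form a coset of $\mathbf H=\ker(\bar r_n,\bar r_{n+1},\epsilon,\be)$. Since $d\geq2$, the character $\be$ has infinite order in $k^\times$. So some central element of $\mathbf G/\mathbf H$ acts on the coefficient modules of $x,y$ by a scalar of infinite order, and on those of $x^c,y^c$ by its inverse. Restriction to $\mathbf H$ is therefore injective on $H^1$, and the first two modules are not isomorphic to the last two. All four are absolutely irreducible, and the first two are isomorphic only if $\omega^{2i}=1$.

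It follows that the additive group $(x,y,x^c,y^c)(\mathbf H)$ spans the sum of the four modules. On our coset, $B$ is a quadratic function on this additive group. Its polarization is a nonzero $k$-bilinear form, so $B$ is not identically zero.

\emph{Step 2. The new primes.}
By (H4) and the Chebotarev theorem, choose regular primes $q'_j$ with $\|q'_j\|\to1$ and with Frobenius not a $p$-th power in $\Upsilon$. They give the variable $Y$. Next choose $q_j$, giving the variable $X$, whose Frobenius approximates $g$ on $T$, $\epsilon$, $\be$ and the four cocycles, and equals $1+Y$ in $\Delta_{q'_j}$. These conditions are compatible, since the former ones involve extensions unramified at $q'_j$. Let $\phi$ and $\tau$ be the limiting Frobenius and inertia generator at $q_j$, so that $\be(\phi)=1+Y$ and $\be(\tau)=1+X$.

\emph{Step 3. Specialization.}
For each $i'$, define linear maps on $\Sel^{(i')}_{Q'}(k)$ by
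\[
a(z)=(z(\tau),z^c(\tau)),\qquad b(z)=(\pi z(\phi),\pi z^c(\phi)).
\]
Then $\ker a=\Sel_Q^{(i')}(k)$. The elements $X,Y$ form a system of parameters of the local ring of $R'/(\varpi,f')$ at $(f,X,Y)$. Hence that ring is dominated by a valuation ring of $k(f')$ in which $X/Y$ has a residue $t$ transcendental over $k$.

A cocycle over this valuation ring satisfies $(\phi-1)z(\tau)=(\tau-1)z(\phi)$. In particular $Y\pi z(\tau)=X\pi z(\phi)$, while $(1-\pi)z(\tau)$ is divisible by $X$. The same applies to $z^c$, so the reduction of $z$ is killed by $a-tb$. The kernel of a matrix over a valuation ring is a direct summand. Therefore
\[
\dim\Sel_{Q'}^{(i')}(k(f'))\leq\dim\ker(a-tb)\leq\dim\ker a .
\]
Expanding at $t=0$, equality on the right forces $b(\ker a)\subset\operatorname{im}a$. For $i'=i$ this would give $z$ with $a(z)=b(x)$. Global reciprocity for $z\cup y^c$ has nonzero terms only at $q_j$ and $q_j^c$, because $f\in\sV$. It reads
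\begin{equation}\label{eq:reciprocity}
\langle z(\tau),y^c(\phi)\rangle\pm\langle y(\phi),z^c(\tau)\rangle=0 .
\end{equation}
This says $B(g)=0$, contrary to Step 1. So the inequality is strict for $i'=i$.
\end{proof}

\section{$p$-adic $L$-functions in auxiliary families}\label{s:L}

We now extend the $p$-adic $L$-function, and the divisibility of \cite{LTX}, to the rings $R$.

\subsection{Open orbit integrals}\label{ss:orbit}

Let $k$ be a nonarchimedean local field. For a tuple $\nu$ of unitary characters, let $I(\nu)$ be the normalized induction from the lower triangular subgroup. In the \emph{Bessel case}, $H=\GL_{N-1}(k)$ acts on $I(\nu)\otimes I(\nu')$, with ranks $N$ and $N-1$. In the \emph{Fourier--Jacobi case}, $H=\GL_N(k)$ acts unitarily on $I(\nu)\otimes I(\nu')\otimes\mathcal S(k^N)$, with both ranks $N$. We use the measures given by the standard differential forms.

In both cases the vectors are sections over a variety on which $H$ has a free open orbit $\xi H$. Put $\Orb(f)=\int_Hf(\xi h)\,dh$. By \cite[Proposition~1.4, Theorem~1.6]{LLSS}, the integral converges absolutely, and for the base point used there
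\begin{equation}\label{eq:LLSS}
\Orb=\Gamma\cdot Z,\qquad\Gamma=\pm\prod_{a+b\leq N}\gamma(\tfrac12,\nu_a\nu'_b),
\end{equation}
where $Z$ is the Rankin--Selberg integral of the Jacquet--Whittaker functions at $\frac12$. Every $H$-invariant functional is a multiple of $\Orb$, by multiplicity one. Changing the base point multiplies $\Orb$ by values of the individual inducing characters, which will be harmless. We take $\xi$ in the big cell. For a small open compact subgroup $J\subset H$, let $f_J$ be the vector supported on the image of $\xi J$ and equal to $1$ on $\xi J$. Then $\Orb(f_J)=\vol(J)$.

For $f\in I(\nu)$ with Whittaker function $W_f$, let $f^\iota\in I(\nu^{-1})$ have Whittaker function $W_f(w_0\,{}^tg^{-1})$. On Schwartz functions let $\iota$ be the Fourier transform.

\begin{lemma}\label{le:local}
We have $\int_H\langle hf,f^\iota\rangle\,dh=e(\nu,\nu')\Orb(f)^2$, where
\[
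e(\nu,\nu')=\pm\prod_{a+b>N}\gamma(\tfrac12,\nu_a\nu'_b)\Big/\prod_{a+b\leq N}\gamma(\tfrac12,\nu_a\nu'_b).
\]
\end{lemma}

\begin{proof}
The invariant pairing is an integral over the open orbit. So the left side is $\Orb(f)\Orb(f^\iota)$, by Fubini's theorem. Apply \eqref{eq:LLSS} to both factors and use the local functional equation of $Z$.
\end{proof}

If $\nu$ is unramified and $\eta$ is ramified, then $\gamma(\frac12,\nu\eta)/\varepsilon(\frac12,\eta)$ depends on $\eta$ only through its conductor. Accordingly, for two functions of a fully ramified character $\eta$ of $\Upsilon_{Q_j}$, we write $a(\eta)\doteq b(\eta)$ if they differ by the value at $\eta$ of a unit of $R_j$, times a nonzero factor depending only on $j$ and the conductor of $\eta$.

\subsection{Theta elements}\label{ss:theta}

Let $G$ be a product of definite unitary groups, and $\Sigma$ a finite set of split places containing those above $p$. Let $\sT$ and $\sN$ be the diagonal and upper unipotent subgroups of $G_\Sigma$, and $\sN_0$ the integral points of $\sN$. A \emph{form} with values in a complete local $O$-algebra is a continuous function on $[G]$ that is smooth away from $p$. For dominant $z\in\sT$, the operator $U_z=\sum_{u\in\sN_0/z\sN_0z^{-1}}uz$ acts on $\sN_0$-invariant forms.

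Suppose that $U_z\phi=\delta(z)\phi$ for a character $\delta$ with unit values. Regard compactly supported functions on $\sN$ as vectors in the unnormalized induction of $\delta$. The rule $uz\cdot1_{\sN_0}\mapsto uz\cdot\phi$ extends by continuity to an integral map $f\mapsto\phi[f]$, defined on the functions that are continuous at $p$ and locally constant elsewhere. If $\phi$ is classical, this map is the restriction of a $G_\Sigma$-equivariant one. This follows from the adjunction of \cite{Eme10} at $p$ and from second adjointness elsewhere.

Now take the pair $H=\mathrm U(n)\subset G=\mathrm U(n)\times\mathrm U(n+1)$ over $F^+$ attached to $\Pi$ in \cite[\S5.3]{LTX}. Let $\phi$ be an $O$-valued ordinary eigenform with base change $\Pi^\vee$. We take it spherical at the split places prime to $p$, and with nonzero local periods at the nonsplit places.

Let $\Sigma$ consist of the places below $p$ and $Q_j$. At a regular prime the principal series remains irreducible modulo $\varpi$, so its spherical vector $f^\circ$ generates the lattice of $O$-valued sections. Replacing $f^\circ$ by $1_{\sN_0}$ at $Q_j$ and twisting by $\be^{-1}\circ\det$ on $\mathrm U(n)$ therefore gives an $R_j$-valued eigenvector $\phi_j$. Put
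\[
\lambda_j=\sum_{h\in[H]/\sK^\Sigma J}\phi_j[f_J](h)\in R_j,\qquad\lambda_Q=\lim\lambda_j .
\]
Here $\sK^\Sigma$ is a fixed neat level, $J_p$ is fixed, and $J_q$ is pro-$q$. The summand is $J$-invariant because it is so at all characters of finite order.

The same definition applies to an ordinary eigenform of any interlacing weight. At a character of finite order, $f_J$ is then the tensor product of the smooth vector $f_J$ with the $H$-invariant algebraic vector. So $\lambda_j(\eta)$ is a classical Bessel period divided by the volume of $\sK^\Sigma J$.

\begin{proposition}\label{pr:theta}
\begin{enumerate}
\item For $\eta$ of finite order, $\lambda_j(\eta)^2$ is a nonzero multiple of $L(\frac12,\Pi\otimes\eta)$. For fully ramified $\eta$ we have $\lambda_j(\eta)^2\doteq L(\frac12,\Pi\otimes\eta)$.
\item The image of $\lambda_\emptyset^2$ generates the same ideal as $\sL_\cF$.
\item Up to a unit, $\lambda_Q\equiv P_r\lambda_{Q^-}\bmod X_r$.
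\end{enumerate}
Part \textup{(1)} holds in any interlacing weight, provided that $\lambda_j\neq0$.
\end{proposition}

\begin{proof}
Complex conjugation in an orthogonal basis preserves the period and takes each representation to its contragredient. The Ichino--Ikeda formula \cite{BPLZZ} thus computes $\lambda_j(\eta)^2$. The local periods at nonsplit places do not depend on $\eta$. Those in $\Sigma$ are given by Lemma \ref{le:local}. The numerator and denominator of $e(\nu,\nu')$ each have $n(n+1)/2$ factors, so the Gauss sums of $\eta$ cancel. This proves (1).

By (1) and \cite[\S5.4]{LTX}, after changing $\lambda_\emptyset^2$ by a unit, its ratio with the $p$-adic $L$-function on $\Upsilon$ depends only on the conductor. Lemma \ref{le:dense}, applied to pairs of characters of equal conductor, shows that the ratio is constant. This gives (2).

For (3), let $\eta$ be unramified at $q=q_{r,j}$. By multiplicity one, the ratio of the two periods is $\vol(H(O_q))/\Orb(f^\circ)$. The Casselman--Shalika constant of $f^\circ$ is a unit, as $q$ is regular. By \eqref{eq:LLSS}, the ratio is a unit times
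\[
\prod_{a+b\leq n+1}L(\tfrac12,(\nu_a\nu'_b)^{-1})^{-1}\prod_{a+b>n+1}L(\tfrac12,\nu_a\nu'_b)^{-1}.
\]
Since $\|q\|\to1$, this tends to $P_r$ up to a unit.
\end{proof}

\begin{lemma}\label{le:weight}
For every $k$ there are an integer $D\geq3$ and a classical ordinary eigenform $\phi'\equiv\phi\bmod p^k$ with the following properties. Its base change is everywhere unramified. At one place above each $p$-adic place of $F^+$, inertia acts on the graded pieces of the corresponding representations $r'_n$ and $r'^\vee_{n+1}$ by
\[
\epsilon^{1-a-2aD}\quad(1\leq a\leq n),\qquad\epsilon^{n+1-b-(2b-1)D}\quad(1\leq b\leq n+1).
\]
Its theta elements satisfy $\lambda'_Q\equiv\lambda_Q\bmod p^k$.
\end{lemma}

\begin{proof}
The adjoint Selmer groups of $r_n$ and $r_{n+1}$ vanish \cite{All16}. So Hida's Hecke algebra is \'etale over weight space at $\phi$, and $\phi$ extends to an analytic family of eigenforms. Purity gives $H^0(F_w,\ad r_n(-1))=H^0(F_w,\ad r_{n+1}(-1))=0$ for $w\nmid p$, so nearby members are unramified outside $p$. Take $D$ divisible by $p-1$ and by a high power of $p$. The resulting form is unramified at $p$ by (H3), and its weights interlace. The construction of $\lambda_j$ is integral and depends continuously on the eigenform and its eigenvalues, uniformly in $j$.
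\end{proof}

\subsection{Modular symbols}

The next proposition handles twists that are not self-dual.

\begin{proposition}\label{pr:symbols}
Let $L=F$ or $K$. Let $\Theta$ be a regular algebraic cuspidal representation of $(\GL_n\times\GL_{n+1})(\A_L)$ of balanced weight, unramified and ordinary at $p$. Assume that it is unramified above $Q_j\cup Q_j^c$, with residually regular Frobenius in each factor. Let $s_0$ be a critical point and $\psi$ a power of $\omega$. Then there are $\cM_j\in R_j$ such that, for fully ramified $\eta$,
\[
\cM_j(\eta)=b_j(\eta)\,L(s_0,\Theta\otimes\psi\eta)\prod_{w\mid pQ_jQ_j^c}\varepsilon(\tfrac12,\psi_w\eta_w)^{-n(n+1)/2}.
\]
Here $b_j(\eta)\doteq1$, and for a fixed finite point $\eta$ the valuation of $b_j(\eta_j)$ is independent of $j$. If $L(s_0,\Theta\otimes\psi\chi)\neq0$ for a fully ramified character $\chi$ of $\Upsilon$, then $\lim\cM_j\neq0$.
\end{proposition}

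\begin{proof}
For $Q=\emptyset$, restrict the measure of \cite[Theorem~A]{Jan} to the characters $\psi\chi$. That measure is built by integrating translates of an integral compactly supported cohomology class over the components of the locally symmetric space of $\GL_n$. The construction applies at any tame level.

Apply it to the class whose components above $Q_j\cup Q_j^c$ are the vectors $f_J$. This class is integral, being an $O$-linear combination of translates of the original one. By \eqref{eq:LLSS} each new local zeta integral is $\vol(J)\Gamma^{-1}$, and $\vol(J)$ cancels against the degree of the covering. This gives the formula. As in Proposition \ref{pr:theta}(3), setting $X_r=0$ multiplies the element for $Q^-$ by Euler factors that are nonzero modulo $\varpi$. The last assertion follows by induction.
\end{proof}

The epsilon factors away from $p$ are units. So for a fixed fully ramified point $\eta$, the values $L(s_0,\Theta\otimes\psi\eta_j)$ are bounded, and they have nonzero limit exactly when $\lim\cM_j$ is nonzero at $\eta$.

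\subsection{The Euler system divisibility}

\begin{proposition}\label{pr:euler}
If $\lambda_Q\neq0$, then $\sD_Q$ divides $\lambda_Q^2$ in $R[1/p]$.
\end{proposition}

\begin{proof}
We check that the argument of \cite[Proposition~5.6.5(1)]{LTX} allows the tame variables. Let $z\colon R\to O_z$ be a point of $\sV$ with values in a finite extension of $O$, such that $\lambda_Q(z)\neq0$. Fix a large $k$. For almost all $j$, the reduction of $z$ modulo $p^{2k}$ factors through $R_j$ and defines a Galois module $T_z$ over $O_z/p^{2k}$.

Up to a unit and a fixed constant, $\lambda_j$ is the element of \cite[\S5.4]{LTX}, with the Hecke operator at $p$ multiplied by integral operators at $Q_j$ that send $f^\circ$ to $f_J$. Make the same change in the classes $\kappa$ of \cite[\S5.5]{LTX}. The reciprocity laws \cite[Theorems~4.2.3 and~4.3.6]{LTX} are stated for arbitrary such operators and levels. They therefore hold for the new elements, once we discard the level-raising primes that share a residue characteristic with $Q_j$.

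Give $T_z$ the condition defined by $T^+$ at $p$, and the unramified condition away from $p,Q_j,Q_j^c$. The classes satisfy these conditions, and the ordinary condition at their level-raising primes, by \cite[Proposition~5.5.6]{LTX}, after multiplication by a power of $p$. That power is independent of $j$. Indeed, it is needed at finitely many fixed places; at the nonsplit ones $\be$ is trivial, and at the split ones the Euler factor is not a zero divisor in $R_j/\varpi$.

At $w\in Q_j\cup Q_j^c$, the local cohomology of $T_z$ is that of the limit representation over $O_z$, reduced modulo $p^{2k}$. Use the condition propagated from $O_z$. Since $z\in\sV$, the limit representation has finite cohomology. So this condition is cartesian, and the conditions at $w$ and $w^c$ are dual. Moreover the local cohomology has length bounded independently of $k$, locally uniformly in $z$. A further bounded power of $p$ thus puts all classes in the Selmer group.

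We obtain a generalized bipartite Euler system modulo $p^{2k}$ for a self-dual cartesian Selmer structure. The remaining hypotheses of \cite[\S5.8]{LTX} concern only $\bV$ and the congruence modules, which are unchanged. The cited argument bounds the length of the Selmer group modulo $p^k$ by twice the valuation of the theta element. Relaxing the conditions at $Q_j\cup Q_j^c$ and letting $k$ grow, we get
\[
\ord\sD_Q(z)\leq2\ord\lambda_Q(z)+C(z),
\]
with $C$ locally bounded on $\sV$. Hence $\lambda_Q^2/\sD_Q$ has no pole along any divisor of the open polydisc.
\end{proof}

\section{Smith theory over $F(\mu_p)$}\label{s:smith}

This section collects three consequences of the presence of a primitive $p$-th root of unity $\zeta$ in $K$. The extension $K/K^+$ is unramified at all finite places, and every split place prime to $p$ has norm $1$ modulo $p$. Let $G_k$ be the unitary group of $\sum_{i=1}^k x_ix_i^c$ over $K^+$, with its standard hyperspecial subgroups $\sK^\circ_v$. Put $N=2n+1$.

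\subsection{The theta function}

Choose a $p$-ordinary CM type of $F$. By (H2) there is a unique pro-$p$ character of $G_F$ that equals $\epsilon\omega^{-1}$ on inertia at the corresponding $p$-adic places and is unramified elsewhere. Its restriction $\mu$ to $G_K$ satisfies
\[
\mu\mu^c=\epsilon,\qquad\bar\mu=1,
\]
and corresponds to an everywhere unramified algebraic Hecke character. Thus $\mu|\cdot|^{-1/2}$ is a splitting character for Weil representations. At a split place $w$ we use the model on $\mathcal S(K_w^N)$ given by $(g\varphi)(x)=\mu(\det g)\varphi(xg)$, and we put $\varphi_w^\circ=1_{O_{K_w}^N}$.

\begin{proposition}\label{pr:one}
After possibly replacing $\mu$ by $\mu^c$, there is a Weil representation of $G_N$ whose Gaussian is fixed by $G_N(K^+\otimes\mathbb R)$, and which has a $\sK_v^\circ$-fixed vector $\varphi_v^\circ$ at every finite place. For a suitable choice of the places $w\mid p$ and a suitable scaling of the theta functional, the following hold.
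\begin{enumerate}
\item If $\varphi$ is $W$-valued at finitely many split places and equals $\varphi_v^\circ$ elsewhere, then $\theta_\varphi$ is $W$-valued on $[G_N]$.
\item The function $\theta=\theta_{\varphi^\circ}$ is congruent to $1$ modulo $\varpi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta_0\in F$ be totally imaginary and positive for the CM type. The product of $\delta_0$ with the different of $F$ comes from an ideal $\mathfrak a$ of $F^+$. As $[K^+:F^+]$ is even, the quadratic character of $K/K^+$ is trivial on $\mathfrak a$. So there is a totally positive $a\in K^+$ such that $a\mathfrak a$ has even valuation at every inert place. Use the skew-hermitian form $a\delta_0\sum x_iy_i^c$ and the standard additive character. At each inert place, which is odd, a multiple of the standard lattice is self-dual and gives $\varphi_v^\circ$. The Gaussian is fixed for one of $\mu,\mu^c$.

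\emph{Integrality.} Let $L_0$ be a positive definite even unimodular lattice of large rank with a fixed-point-free automorphism of order $p$. A sum of copies of an even unimodular overlattice of $E_8\otimes A_{p-1}$ will do. Put $L=L_0\otimes F^+$. With $\zeta$ acting on $L_0$, the space $L\otimes_{F^+}F$ is a definite skew-hermitian space over $K$. In the Schr\"odinger model on $L$, its theta functional is the evaluation at a point with CM by $F$ of the Hilbert modular forms
\[
\vartheta_\varphi=\sum_{x\in L}\varphi(x)q^{(x,x)/2}.
\]

For $W$-valued $\varphi$ these are integral $p$-adic modular forms, by the $q$-expansion principle. The support of $\varphi_p$ is immaterial, since dilation by $p$ is a power of the Frobenius operator, which permutes the canonical lifts. If $\varphi_0$ is the characteristic function of $L_0\otimes\widehat O_{F^+}$, then $\vartheta_{\varphi_0}\equiv1\bmod p$, because $\zeta$ acts freely on nonzero vectors. Thus $\vartheta_\varphi/\vartheta_{\varphi_0}$ is $W$-valued at the CM point of the Igusa tower \cite[\S5.1]{Kat78}. The Igusa structure at that point is the splitting $F_v=F_w\oplus F_{w^c}$. So these values are those of the theta functional in a split model at $p$; this fixes our choice of $w$. Away from $p$, the lattice of $W$-valued functions is stable and, up to scaling, independent of the model.

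Hence the theta functional of $L\otimes_{F^+}F$ can be scaled so that it is integral and takes a unit value on a $\zeta$-invariant vector. Our space $K^N$ is an orthogonal summand of $L\otimes_{F^+}F$, and the functional is the tensor product of those of the two summands. Contracting the invariant vector with the second factor, we obtain the same two properties for $K^N$. With weak approximation at $p$, this gives (1).

\emph{The congruence.} Modulo $\varpi$, each local lattice is the direct sum of the line through $\varphi_v^\circ$ and a free module over the group algebra of the central subgroup $\mu_p$. At a split place the complement consists of the functions vanishing at $0$. At an inert place, use the lattice model, in which $\zeta$ permutes the nonzero cosets freely. So the $\mu_p$-invariants of the restricted tensor product, modulo norms, form the line through $\varphi^\circ$.

The theta functional is $\mu_p$-invariant, so it kills norms modulo $\varpi$. It is nonzero on some invariant vector, hence on $\varphi^\circ$, and we scale that value to $1$. An element $g$ at a split place prime to $p$ acts on the line by $\bar\mu(\det g)=1$. Such elements act transitively on $[G_N]/\prod_v\sK_v^\circ$, by strong approximation and the Chebotarev theorem. This proves (2).
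\end{proof}

\subsection{Restriction to fixed points}

Fix a split place $v_0$ of $K^+$ with Frobenius $\tau_0$, whose residue characteristic is unramified in $K$ and exceeds $N+1$. A level whose component at $v_0$ is the pro-unipotent Iwahori subgroup is neat.

Let $\Sigma$ be a finite set of split places containing $v_0$ and those above $p$. Let $\sK$ be the product of $\sN_0$ at $p$, the pro-unipotent Iwahori subgroups at the other places of $\Sigma$, and $\sK_v^\circ$ elsewhere. Let $\cH$ be the algebra generated by the $U_z$ and the spherical Hecke operators at split places outside $\Sigma$.

Put $\sigma=\operatorname{diag}(1,\zeta,1,\ldots,\zeta,1)\in G_N(K^+)$. Its centralizer is $M=G_n\times G_{n+1}$, with $G_n$ acting on the even coordinates. Put $X=[G_N]/\sK$ and $X_M=[M]/(\sK\cap M)$. Modulo $p$, intersecting double cosets with $M$ is a ring homomorphism $\Br$ on $\cH$ \cite{TV16}. It sends $U_z$ to $U_z$. Since $\|v\|\equiv1$, it sends the Hecke polynomial at a split place $v$ to the product of the two Hecke polynomials.

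\begin{lemma}\label{le:brauer}
Let $\phi$ be a locally constant function on $X_M$, with values in a finite $\F$-algebra, that transforms by a character of the integral torus at $\Sigma\setminus\{v_0\}$. Then there is a locally constant function $\Phi$ on $X$ with the same character such that $(h\Phi)|_{X_M}=\Br(h)\phi$ for every $h\in\cH$.
\end{lemma}

\begin{proof}
Let $\sigma$ act by conjugation. Suppose that $g\sK$ is a $\sigma$-fixed coset and that $mg\in\gamma m'\sK$, with $m,m'\in M(\A_{K^+}^\infty)$ and $\gamma$ rational. Then $\gamma^{-1}\sigma\gamma\sigma^{-1}$ lies in a conjugate of $\sK$, so it is trivial by neatness. Thus $X_M$ embeds in $X^\sigma$, and $mg$ lies in $X_M$ exactly when $g\sK$ meets $M$.

The subset $X_M$ is closed in $X^\sigma$. It is also open, because near the base point of $G_N(K^+_p)/\sN_0$ the fixed locus of $\sigma$ is the image of $M$. Extend $\phi$ equivariantly to a small compact open stable neighbourhood of $X_M$, and by zero outside. If the neighbourhood is small enough, the extension $\Phi$ is $\sigma$-invariant and vanishes on $X^\sigma\setminus X_M$.

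For a double coset $h$ we have $(h\Phi)(m)=\sum_{g\sK\subset h}\Phi(mg)$. The free $\sigma$-orbits contribute zero in characteristic $p$. A fixed coset contributes only if it meets $M$. What remains is $(\Br(h)\phi)(m)$.
\end{proof}

\subsection{Freeness}\label{ss:free}

Fix $r'_n,r'_{n+1}$ as in Lemma \ref{le:weight}, and put $V'=r'_n\otimes r'_{n+1}(n)$. Over $K$, define
\[
\rho_{a_0}=r'_n\otimes\mu^{-n-1},\qquad\rho_{b_0}=r'^\vee_{n+1}(-n)\otimes\mu^{-n}.
\]
Both are conjugate self-dual with multiplier $\epsilon^{1-N}$, and
\begin{equation}\label{eq:V}
\Hom(\rho_{b_0},\rho_{a_0})\otimes\mu=V'|_{G_K}.
\end{equation}
Their sum is ordinary with distinct Hodge--Tate weights, and $\rho_{a_0}$ supplies the even graded pieces of its filtration.

Let $R_A$ be the ring of polarized deformations of $\bar\rho_{a_0}$ with this multiplier that are unramified outside $p$ and $v_0$, and ordinary at $p$ with the same inertial characters as $\rho_{a_0}$ \cite{CHT}. Let $S_A$ be the module of ordinary forms on $G_n$ of the corresponding weight and of level $\sK$, with $\Sigma$ minimal, localized at a maximal ideal of $\cH$ given by the base change of $r'_n$. It is nonzero, by solvable base change and descent. It is an $R_A$-module \cite{Ger19}, after twisting Galois representations by $\mu^{-n-1}$. Define $R_B$ and $S_B$ likewise from $\rho_{b_0}$. All the weights involved are powers of norms from $K_w$ to $\Q_p$, so they are trivial modulo $p$ and on $\mu_p$.

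\begin{proposition}\label{pr:free}
The module $S_A$ is free over $R_A$, and $S_B$ is free over $R_B$.
\end{proposition}

\begin{proof}
We use the Taylor--Wiles method, which needs two modifications because $\zeta\in K$; for the first, compare \cite{Tho17}. We treat $S_A$. For a set $\mathcal Q$ of split places with regular Frobenius, let $S_{\mathcal Q}$ be the localized module with $\mathcal Q$ added to $\Sigma$. Let $\Delta_{\mathcal Q}$ and $\Delta_0$ be the $p$-parts of the finite tori at $\mathcal Q$ and $v_0$. As usual, the $\Delta_{\mathcal Q}$-coinvariants of $S_{\mathcal Q}$ are $S_A$.

First consider deformations that are unramified at $v_0$ and arbitrary at $\mathcal Q$. By (H3), the local terms at $p$ and $\infty$ in Wiles's formula cancel. The group $H^0(K^+,\ad\bar\rho_{a_0}(1))$ is the line of scalars. Hence the tangent space has dimension $n|\mathcal Q|-1+h^\perp$, where $h^\perp$ is the dimension of the dual Selmer group. By (H4), for every $k$ we can choose $\mathcal Q$ of a fixed size, with norms $1$ modulo $p^k$, that kills all dual Selmer classes except the line inflated from $\Gal(K(\mu_{p^k})/K^+)$. The tangent space then has dimension at most $n|\mathcal Q|$.

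Second, the diagonal $\mu_p$ acts trivially on $S_{\mathcal Q}$. We claim that $S_{\mathcal Q}$ is free over $O[(\Delta_0\times\Delta_{\mathcal Q})/\mu_p]$, also for $\mathcal Q=\emptyset$. Its reduction is a direct summand of the functions on a finite double coset space. By \cite{Bro85}, it suffices to show that its Brauer quotient at each subgroup of order $p$ vanishes.

The fixed points of such a subgroup come from centralizers of noncentral rational elements $\gamma$ with $\gamma^p\in\mu_p$. Since the rank is less than $p$, we have $\gamma^p=1$, so the centralizer is a product of at least two unitary groups. The spherical operators act on functions on the fixed set through the Brauer homomorphism \cite{TV16}. The residual Galois representations that occur there are therefore reducible, and the localization vanishes. This proves the claim.

Now patch the $\Delta_0$-coinvariants of the $S_{\mathcal Q}$. They are free over $O[\Delta_{\mathcal Q}/\mu_p]$, and $\Delta_{\mathcal Q}/\mu_p$ surjects onto $(\Z/p^{k-1})^{n|\mathcal Q|}$. By \cite[Theorem~2.1]{Dia97}, $S_A/I$ is free over $R_A/I$, where $I$ is the augmentation ideal of $\Delta_0$. Global reciprocity for the determinant, evaluated at $\zeta$, shows that $R_A$ is an $O[\Delta_0/\mu_p]$-algebra. As $S_A$ is flat over $O[\Delta_0/\mu_p]$, it is free over $R_A$.
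\end{proof}

In particular $R_A$ and $R_B$ are finite, flat and reduced. After enlarging $O$, their points $a,b$ are $O$-valued. They give representations $\rho_a,\rho_b$ attached to cuspidal automorphic representations.

\section{The main conjecture}\label{s:main}

The heart of the matter is the following statement. We keep the form $\phi'$ of \S\ref{ss:free}.

\subsection{The key divisibility}

\begin{theorem}\label{th:key}
Let $Q$ be an auxiliary datum with $\lambda'_Q\neq0$. If $f$ is a prime element of $R/\varpi$ with $s(f)=0$, then $f$ does not divide $\bar\lambda'_Q$.
\end{theorem}

We first set up the forms on $G_N$. Let $R_j^\circ$ be the quotient of $R_j$ by the norm elements of the groups $\Delta_q$. Its characters are ramified at all of $Q_j$, and sequences in $R_j^\circ$ still have limits in $R$. Let $\Sigma$ consist of $v_0$ and the places above $p$ and $Q_j$. Order the Frobenius eigenvalues of $\bar\rho_{a_0}$ and $\bar\rho_{b_0}$ at $Q_j$. Pulling back along $\Br$, we obtain a maximal ideal of $\cH$.

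Let $S_j$ be the localization at this ideal of the module of $R_j^\circ$-valued ordinary forms on $X$ with the following character of the integral torus at $p$ and $Q_j$: the weight of $\rho_{a_0}\oplus\rho_{b_0}$, multiplied by $\be$ on each even coordinate. By Hida theory \cite{Ger19}, $S_j$ is finite free and commutes with base change. At characters of finite order it consists of classical forms.

Fix a strictly dominant $z\in\sT$. Let $\sT_0$ be the integral torus at $p$ and $Q_j$, times its principal congruence subgroup at $v_0$. Put $J_e=\sN_0\sT_0\cdot z^{-e}({}^t\sN_0)z^e$. For a function $\vartheta$ on $[G_N]/\prod_v\sK_v^\circ$, define
\begin{equation}\label{eq:pairing}
[\Phi,\Psi]_\vartheta=\lim_{e\to\infty}\ \sum_{g\in[G_N]/\sK^{\circ,\Sigma}J_e}\Phi(g)\,(U_z^{-e}\Psi)(g^cz^e)\,\vartheta(g).
\end{equation}
For $\vartheta=1$ this is Hida's pairing $[\Phi,\Psi]$. It is perfect, and $\cH$ is self-adjoint for it. By Proposition \ref{pr:one},
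\begin{equation}\label{eq:congruence}
[\Phi,\Psi]_\theta\equiv[\Phi,\Psi]\pmod\varpi .
\end{equation}

An eigenvector in $S_j$ has \emph{type} $(a,b)$ if its Galois representation is $\rho_a\be\oplus\rho_b$, and its $U_z$-eigenvalues place the local characters of $\rho_a\be$ in the even positions. The theorem follows from two propositions, proved below.

\begin{proposition}\label{pr:vectors}
If $s(f)=0$, there are $\Phi_j,\Psi_j\in S_j$ and an integer $C$, independent of $j$, such that:
\begin{enumerate}
\item $p^C\Phi_j$ is a sum of eigenvectors of types $(a_0,b)$, and $p^C\Psi_j$ is a sum of eigenvectors of types $(a,b_0)$;
\item the reduction of $\lim[\Phi_j,\Psi_j]$ modulo $\varpi$ is not divisible by $f$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{pr:period}
Assume $\lambda'_Q\neq0$. If $\Phi_j$ and $\Psi_j$ are eigenvectors of types $(a_0,b)$ and $(a,b_0)$, then $\lambda'_Q$ divides $\lim[\Phi_j,\Psi_j]_\theta$ in $\widetilde R[1/p]$.
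\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:key}]
Take the vectors of Proposition \ref{pr:vectors} and put $\Xi=\lim[\Phi_j,\Psi_j]_\theta$. By bilinearity and Proposition \ref{pr:period}, $\lambda'_Q$ divides $\Xi$ in $\widetilde R[1/p]$. Hence $\bar\lambda'_Q$ divides $\Xi\bmod\varpi$. By \eqref{eq:congruence}, the latter is not divisible by $f$.
\end{proof}

\subsection{Endoscopic vectors}

\begin{proof}[Proof of Proposition \ref{pr:vectors}]
Let $\TT$ be the $R_j^\circ$-algebra generated by $\cH$ on $S_j$. At a chosen place $w$ above $v\in\Sigma$, the operators $U_z$ give characters $\xi_{w,1},\ldots,\xi_{w,N}$ of $G_{K_w}$ with values in $\TT$. At a classical point these are the constituents of the local Galois representation, in the order of the ordinary filtration if $w\mid p$. They are pairwise distinct: this holds residually at $p$ and $v_0$, and at $Q_j$ it follows from regularity and the ramification of $\be$. So $\cH$ acts semisimply on classical specializations, and identities in $\TT$ can be checked at classical points.

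\emph{Step 1. A reducible quotient.} Put $A_j=R_j^\circ/(\varpi,\mathfrak m^j)$, where $\mathfrak m$ is the maximal ideal. Stabilizing at $Q_j$ and twisting the first factor by $\be\circ\det$ embeds $S_A\otimes S_B\otimes A_j$ in the functions on $X_M$. By Lemma \ref{le:brauer}, an operator that kills $S_j$ kills this module. By Proposition \ref{pr:free}, we obtain homomorphisms
\begin{equation}\label{eq:quotient}
\TT\longrightarrow R_A\otimes R_B\otimes A_j\longrightarrow A_j .
\end{equation}
The first sends the pseudocharacter of $G_K$ over $\TT$ to that of $\rho_A^{\rm univ}\be\oplus\rho_B^{\rm univ}$. Let $\mathfrak p$ be the kernel of the composite.

\emph{Step 2. Removing the stable forms.} The faithful Cayley--Hamilton quotient of $\TT[G_K]$ is a generalized matrix algebra \cite[\S1.4--1.5]{BC09}. Let $\rho^{(1)},\rho^{(2)}$ be its diagonal blocks, of sizes $n,n+1$, and let $\cB,\mathcal C$ be the off-diagonal modules. The upper right block gives a class in $H^1(K,\bV\otimes\be\otimes\cB/\mathfrak p\cB)$. It remains nonzero in every nonzero quotient of $\cB/\mathfrak p\cB$.

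This class is unramified outside $\Sigma$, and local cohomology above $v_0$ vanishes since $\bV^{\tau_0}=0$. At every $w\mid p$ the ordinary relation $\prod_{k=1}^N(g_k-\xi_{w,k}(g_k))=0$ holds, because it holds at classical points. By (H3), the extension therefore has a filtration with these characters in this order. So the class comes from $T^+$.

Since $p\nmid[K:F]$, the class is an element of $\bigoplus_i\ker(u_j^{(i)}\otimes\cB/\mathfrak p\cB)$, and its coordinates generate $\cB/\mathfrak p\cB$. Thus $\prod_i\det u_j^{(i)}$ lies in the Fitting ideal of $\cB/\mathfrak p\cB$. Lift it to an element $t_0$ of the Fitting ideal of $\cB$. Then $t_0\cB\mathcal C=0$. So at a classical point where $t_0\neq0$, the Galois representation is $\rho^{(1)}\oplus\rho^{(2)}$.

\emph{Step 3. The places above $Q_j$.} For such a place $w$, choose $g_w$ to be a Frobenius or an inertia generator, in such a way that $\lim\be(g_w)\not\equiv1\bmod f$. This is possible because $X_i$ and $\lim\be(\Fr_{q_{i,j}})-1$ are coprime modulo $\varpi$. Put
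\[
t=t_0\prod_w\prod_{l\ \rm odd}\det\bigl(\xi_{w,l}(g_w)-\rho^{(1)}(g_w)\bigr).
\]
Let $\Delta\in R/\varpi$ be the limit of the images of $t$ in $A_j$. The element $\lim\be(g_w)$ is transcendental over $\F$ in $k(f)$, and $s(f)=0$. Hence $f\nmid\Delta$.

At a classical point where $t\neq0$, the block $\rho^{(1)}$ has exactly the even characters at every place of $\Sigma$. So $\rho^{(1)}\be^{-1}$ and $\rho^{(2)}$ are unramified at $Q_j$, by regularity. Each is polarized, since their dimensions differ. They are therefore $\rho_a$ and $\rho_b$ for points $a,b$ of $R_A,R_B$.

\emph{Step 4. The vectors.} The rings $R_A,R_B$ are generated by traces. Lift any of their elements to $\TT$ by writing it as a polynomial in traces and substituting the traces of $\rho^{(1)}\be^{-1}$ or $\rho^{(2)}$. By uniqueness of the decomposition of a pseudocharacter \cite[Proposition~1.5.1]{BC09}, these lifts are compatible with \eqref{eq:quotient} and with the classical points of Step 3.

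Let $t_A$ generate the annihilator of $\ker a_0$ in $R_A$, and define $t_B$ from $b_0$. For any $x,y\in S_j$, the vectors $\Phi_j=tt_Ax$ and $\Psi_j=tt_By$ satisfy (1). Here $p^C$ is a common denominator of the idempotents of $R_A[1/p]$ and $R_B[1/p]$.

Modulo $\varpi$, the elements $t_A,t_B$ are nonzero and are killed by the maximal ideals. By freeness, there is $\phi_M\in S_A\otimes S_B$ such that $t_At_B\phi_M$ takes a unit value at some $m\in X_M$. By Lemma \ref{le:brauer}, there is $x\in S_j$ such that the image of $(t^2t_At_Bx)(m)$ in $A_j$ is a unit times that of $t^2$. Choose $y$ so that $[\,\cdot\,,y]$ is evaluation at $m$. Then $[\Phi_j,\Psi_j]=(t^2t_At_Bx)(m)$. Its limit modulo $\varpi$ is $\Delta^2$ up to a unit, which proves (2).
\end{proof}

\subsection{Fourier--Jacobi periods}

\begin{proof}[Proof of Proposition \ref{pr:period}]
We may assume that $\Xi=\lim[\Phi_j,\Psi_j]_\theta$ is nonzero.

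\emph{Step 1. Periods in four variables.} Twisting by characters of the determinant extends $\Phi_j,\Psi_j$ to families $\Phi,\Psi$ with Galois representations
\[
\rho_{a_0}\eta_1\oplus\rho_b\eta_2,\qquad\rho_a\eta_3\oplus\rho_{b_0}\eta_4 .
\]
Here $\eta_1/\eta_2$ and $\eta_3/\eta_4$ are ramified at $Q_j$. In the limit the $\eta_i$ are four independent points of $\widetilde R$. Let $\delta,\delta'$ be the $U_z$-eigenvalues. By \S\ref{ss:theta} and Proposition \ref{pr:one}(1), the map
\[
f_1\otimes f_2\otimes\varphi\longmapsto\bigl(g\mapsto\Phi[f_1](g)\,\Psi[f_2](g^c)\,\theta_\varphi(g)\bigr)
\]
is integral. The \emph{period} of a $J$-invariant vector is the sum of its image over $[G_N]/\sK^{\circ,\Sigma}J$. Because of the conjugation, the second factor is induced from the upper triangular subgroup. So $\xi=(1,1,(1,\ldots,1))$ lies in the open orbit.

At $v\in\Sigma$ we use two vectors. The \emph{open} vector is $f_J$. The \emph{closed} vector is defined when $\delta=\delta'$ on $\sT_{0,v}$. It is $e_J\otimes\varphi_v^\circ$, where $J=J_{e,v}$, and $e_J$ is the $J$-invariant section supported on the $J$-orbit of $(1,1)$ with value $1$ there. Put $\chi_k=\mu\delta_k/\delta'_k$. At a classical point and for $v\neq v_0$, summing over the torus gives
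\begin{equation}\label{eq:tate}
\Orb(e_J\otimes\varphi_v^\circ)=\vol(J)\prod_{k=1}^NL(0,\chi_k).
\end{equation}
At $v_0$ the right side is multiplied by the order of the finite torus if all $\chi_k$ are unramified, and by zero otherwise.

For $0\leq i\leq r$, let $Z_i$ be the locus where $\eta_1/\eta_3$ and $\eta_2/\eta_4$ are unramified at $q_{i+1},\ldots,q_r$. On $Z_i$, let $\cP_{i,j}$ be the period of the vector that is closed above these primes and open at the other places of $\Sigma$. Put $\cP_i=\lim\cP_{i,j}$. By multiplicity one and \eqref{eq:tate},
\begin{equation}\label{eq:improve}
\cP_i|_{Z_{i-1}}=\mathcal E_i\,\cP_{i-1},\qquad\mathcal E_i=\lim\prod_{w\mid q_{i,j}}\prod_kL(0,\chi_{k,w})^{-1}.
\end{equation}
The series $\mathcal E_i$ involves only $\eta_1/\eta_3$ and $\eta_2/\eta_4$. It is nonzero by the definition of an auxiliary datum.

Where $\eta_1=\eta_3$ and $\eta_2=\eta_4=1$, the period of the vector that is closed everywhere is \eqref{eq:pairing}. Indeed $e_{J_e}$ and $1_{\sN_0}\otimes1_{z^e\sN_0z^{-e}}$ agree modulo ideals tending to zero. So on this locus $\Xi$ is a constant multiple of $\cP_0$. The constant comes from \eqref{eq:tate} at $p$ and $v_0$, and is finite by temperedness.

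\emph{Step 2. The Ichino--Ikeda formula.} At a classical point, $\Phi$ and $\Psi$ are zero or generate tempered representations $\pi_1,\pi_2$, which occur with multiplicity one \cite{Mok,KMSW}. Their components in $\Sigma$ are principal series. Conjugation preserves the period and takes each representation to its contragredient. By \cite[Theorem~1.4]{BLX} and Lemma \ref{le:local}, the square of the period of a $J$-invariant vector $f$ is
\begin{equation}\label{eq:II}
C_j\,c(\Phi)c(\Psi)\,\frac{L^\Sigma(0,\pi_1\times\pi_2^\vee\otimes\mu)}{L^\Sigma(1,\pi_1,\mathrm{Ad})L^\Sigma(1,\pi_2,\mathrm{Ad})}\prod_{v\in\Sigma}e_v\,\frac{\Orb(f_v)^2}{\vol(J_v)^2}.
\end{equation}
Here $C_j$ is independent of the point. The number $c(\Phi)$ is the ratio of the Petersson pairing to the product of the local pairings, up to values of characters of $\pi_1$; it depends only on $\Phi$. The same holds for $c(\Psi)$. If $\nu_k,\nu'_l$ are the unitary inducing characters of $\pi_{1,v},\pi_{2,v}$, then
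\[
e_v=\pm\prod_{k\geq l}\gamma(0,\mu\nu_k/\nu'_l)\Big/\prod_{k<l}\gamma(0,\mu\nu_k/\nu'_l).
\]

\emph{Step 3. Nonvanishing of the other twists.} Let $\cM_j^{(i)}$ be the element of Proposition \ref{pr:symbols} for $L(0,V'\otimes\omega^i\eta)$ over $F$. We show that every $\cM^{(i)}=\lim\cM_j^{(i)}$ is nonzero. Put $H_{ab}=\Hom(\rho_b,\rho_a)$. We claim that for a fixed fully ramified point $\eta$, the following holds at $\eta_j$, with $L$-functions over $K$:
\begin{equation}\label{eq:ratio}
[\Phi_j,\Psi_j]_\theta^2=\beta_j\,[\Phi_j,\Phi_j][\Psi_j,\Psi_j]\,\frac{L(0,V'\eta_j)\,L(0,H_{ab}\mu^c\eta_j)}{L(1,H_{a_0b}\eta_j)\,L(1,H_{ab_0}\eta_j)},\qquad\beta_j\text{ bounded}.
\end{equation}

Apply \eqref{eq:II} to the closed vector. The map $f\mapsto f^\iota$ is the standard intertwining operator times Shahidi's local coefficient $C_v$, which is a product of factors $\gamma(0,\nu_k/\nu_l)$ with $k\neq l$ \cite{Sha81}. Hence $[\Phi_j,\Phi_j]$ is $c(\Phi)\prod_vC_v/\vol(\sT_{0,v})$, up to character values and the volume of $\sK^{\circ,\Sigma}$. That volume cancels against $C_j$. The $L$-values not displayed in \eqref{eq:ratio} are independent of $j$. The local factors at $p$ and $v_0$ take finitely many values.

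It remains to see that the local factor above $Q_j$ is a unit once the $L$-functions are completed. Every $L$-factor or $\gamma$-factor with $k\neq l$ is a unit, because its character is ramified or residually nontrivial. The terms with $k=l$ in the two adjoint factors give $\zeta_v(1)^{2N}$, which cancels $\vol(\sT_{0,v})^2$. By \eqref{eq:tate}, the other terms with $k=l$ give
\[
\frac{\gamma(0,\chi_k)L(0,\chi_k)^2}{L(0,\chi_k)L(1,\chi_k^{-1})}=1 .
\]
This proves \eqref{eq:ratio}.

As $D\geq3$, Proposition \ref{pr:symbols} applies to all four $L$-values in \eqref{eq:ratio}. Those in the denominator never vanish \cite{Sha81}, so their limit series are nonzero. By Lemma \ref{le:dense}, choose $\eta$ at which these two series and $\Xi$ are nonzero. The pairings are integral, so \eqref{eq:ratio} shows that
\[
L(0,V'\eta_j/K)=\prod_iL(0,V'\otimes\omega^i\eta_j)
\]
is bounded away from zero. Each factor is bounded, so each has nonzero limit. Thus $\cM^{(i)}\neq0$.

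\emph{Step 4. Separation of variables.} Apply \eqref{eq:II} to the open vector, and put $\eta=\eta_1/\eta_4$. By \eqref{eq:V}, the only factors involving both $\eta_1$ and $\eta_4$ are $L^\Sigma(0,V'\eta/K)$ and the factors of $e_v$ with $k$ even and $l$ odd. Exactly half of these pairs have $k<l$. So for fully ramified $\eta$ their Gauss sums at $p$ and $Q_j$ cancel. The factors at $v_0$ are values of a unit of $R_j$, since $\bV^{\tau_0}=0$.

The epsilon factors in $\prod_{i\neq0}\cM_j^{(i)}(\eta)$ also cancel, on pairing $(i,w)$ with $(-i,w^c)$. By Proposition \ref{pr:theta}(1), the product of the factors involving both $\eta_1$ and $\eta_4$ is therefore $\cL_j(\eta)$ times a function of the conductor, where
\[
\cL_j=(\text{a unit})\cdot\lambda_j'^{\,2}\prod_{i\neq0}\cM_j^{(i)} .
\]
The limit $\cL$ is nonzero by Step 3. Write $\cP=\cP_r$ as a function of $(\eta_1,\eta_4)$, keeping $\eta_2,\eta_3$ as parameters. We obtain
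\begin{multline*}
\cP(\eta_1,\eta_4)^2\,\cP(\eta'_1,\eta'_4)^2\,\cL(\eta_1/\eta'_4)\,\cL(\eta'_1/\eta_4)\\
=\cP(\eta_1,\eta'_4)^2\,\cP(\eta'_1,\eta_4)^2\,\cL(\eta_1/\eta_4)\,\cL(\eta'_1/\eta'_4)
\end{multline*}
at all finite points of our families where the four quotients are fully ramified with equal conductors. By Lemma \ref{le:dense} this is an identity of power series.

Suppose $\cP\neq0$, and let $h\nmid p$ be a prime element of $\widetilde R$. The prime element $h(\eta_1/\eta_4)$ divides no nonzero series that is independent of $\eta_1$ or of $\eta_4$. Taking orders along it gives
\[
2\ord_h\cP=\ord_h\cL\geq2\ord_h\lambda'_Q .
\]
So $\lambda'_Q(\eta_1/\eta_4)$ divides $\cP_r$ after inverting $p$. This is also true if $\cP_r=0$.

\emph{Step 5. Descent.} On each $Z_i$, the quotient $\eta_1/\eta_4$ is a coordinate independent of $\eta_1/\eta_3$ and $\eta_2/\eta_4$. Hence $\lambda'_Q(\eta_1/\eta_4)$ is coprime to the $\mathcal E_i$ after inverting $p$. By \eqref{eq:improve} it divides $\cP_{r-1},\ldots,\cP_0$ in turn. Therefore $\lambda'_Q$ divides $\Xi$.
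\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{pr:theta}, $\lambda_Q\neq0$ for every auxiliary datum $Q$. By Proposition \ref{pr:euler}, $\sD_Q\neq0$ and
\[
\varrho_Q=\lambda_Q^2/\sD_Q\in R[1/p].
\]
The Euler factors in Lemma \ref{le:selmer}(1) and Proposition \ref{pr:theta}(3) cancel. So setting $X_r=0$ sends $\varrho_Q$ to $\varrho_{Q^-}$, up to a unit.

We have $\ord_\varpi\varrho_Q\geq-\ord_\varpi\sD_Q\geq-\ord_\varpi\sD_\emptyset$. Choose $Q$ with $\ord_\varpi\varrho_Q$ minimal. Every extension $Q'$ of $Q$ has the same order, so $\bar\varrho_{Q'}$ specializes to $\bar\varrho_Q$ up to a unit.

Suppose that $\bar\varrho_Q$ has a prime factor $f$. If $s(f)>0$, take $Q'$ as in Proposition \ref{pr:lower}. Then $\bar\varrho_{Q'}$ lies in $(f,X,Y)$ but not in $(X,Y)$. So it has a prime factor $f'$ with the same two properties, and $s(f')<s(f)$. After finitely many steps we may assume $s(f)=0$.

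Now $f$ divides $\bar\varrho_Q$, hence $\bar\lambda_Q$. By Lemma \ref{le:weight}, there is $\phi'$ with $\bar\lambda'_Q=\bar\lambda_Q$. This contradicts Theorem \ref{th:key}.

Thus $\bar\varrho_Q$ is a unit. So $\varrho_Q$, and with it $\varrho_\emptyset$, is a power of $\varpi$ times a unit. The theorem follows from Lemma \ref{le:selmer}(2) and Proposition \ref{pr:theta}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:main}]
By Proposition \ref{pr:theta}(1), the central value vanishes exactly when $\lambda_\emptyset(\chi)=0$. We have just shown that this is equivalent to $\sD_\emptyset(\chi)=0$. The kernel of $u^{(0)}$ at $\chi$ is $H^1_f(F,V\otimes\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:elliptic}]
The symmetric powers are automorphic \cite{NT}, and (H1), (H3) and (H5) hold by assumption. For large $p$, (H2) follows from \cite[Theorem~1.2.4(1)]{LTX}. By \cite{Ser72}, $G_K$ acts on $A[p]\times A'[p]$ through the full group $\SL_2(\F_p)^2$ for large $p$. This group is perfect and acts absolutely irreducibly on $\bV$, and its symmetric power images are enormous \cite[\S7.1]{ACC}.

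Let $y$ generate $\F_p^\times$ and put $g=\operatorname{diag}(y,y^{-1})$. Take $\tau_0=(g,g)$. For $\tau_1$, take $g^2$ in the factor with odd symmetric power and $g$ in the other. This verifies (H4), and Theorem \ref{th:main} applies.
\end{proof}

\end{document}
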